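\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxed]{algorithm}
\usepackage{algorithmic}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}

\title{Near-stable matchings in polylogarithmically many rounds\\ via cutoff descent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how quickly a stable matching can be approximated in parallel and in a distributed network. For preference lists of unbounded length, the known polylogarithmic-round algorithms may leave blocking pairs even after a small fraction of the agents is discarded. We show that this can be avoided. For every $\alpha>0$ we compute, deterministically and in $(\log n/\alpha)^{O(1)}$ rounds, a matching $M$ that has no justified envy and becomes exactly stable when at most $\alpha|M|$ empty seats are closed. The algorithm works for arbitrary preferences and capacities, and it also gives an NC approximation scheme. It repeatedly lowers admission cutoffs in coarse steps while keeping all schools within capacity. Polynomial dependence on both $\log n$ and $1/\alpha$ is necessary in the distributed model. In contrast, we show that bounding the number of blocking pairs by $\varepsilon|M|$ takes $\Omega(\sqrt{n/\varepsilon})$ rounds.
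\end{abstract}

\section{Introduction}

Stable matchings are used to assign pupils to schools and doctors to hospitals, and the deferred acceptance algorithm of \citet{GS62} finds one in linear time. That algorithm is sequential, since each rejection may cause the next one. Whether a stable matching can be found in polylogarithmic parallel time is a long-standing question \citep{GI89,MS92}. If the agents themselves form a communication network, exact stability takes a linear number of rounds \citep{FKPS10}. This has led to the study of fast algorithms for approximate stability.

For lists of unbounded length, the known fast algorithms tolerate many blocking pairs. The algorithm of \citet{OR15} takes polylogarithmically many rounds and allows an $\varepsilon$ fraction of all acceptable pairs to block. They also observe that, once a small fraction of the agents is discarded, no remaining pair can both improve by an $\varepsilon$ fraction of their lists. This guarantee has two relaxations: some agents are discarded, and the others may still block. It leaves the following question open.

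\begin{quote}
Can one compute, in polylogarithmically many rounds or in NC, a matching that is \emph{exactly} stable once a small fraction of the market is set aside?
\end{quote}

To our knowledge, all previous distributed algorithms with such a guarantee need a number of rounds polynomial in the list length. The difficulty is that priorities must be respected down to a single rank, whereas a fast algorithm has to skip many ranks at a time.

We answer the question positively. Our starting point is the cutoff-decreasing algorithm that \citet{ABB24} designed for matching under distributional constraints. A matching induced by cutoff scores is automatically fair, so one only has to lower the cutoffs for as long as the outcome stays feasible. Their algorithm lowers one cutoff by one point at a time. We show that polylogarithmically many coarse versions of this descent find cutoffs that almost clear the market.

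\subsection{Contributions}

We consider $n$ agents, who are applicants and schools, with a set $E$ of acceptable pairs. We call a matching $M$ \emph{$\alpha$-near-stable} if it is stable after at most $\alpha|M|$ empty seats are closed. In the marriage model this says that all blocking pairs involve one of at most $\alpha|M|$ single women.

\begin{theorem}\label{thm:main}
For every $\alpha\in(0,1)$, an $\alpha$-near-stable matching $M$ and the seats to be closed can be computed deterministically
\begin{enumerate}
\item in $O(\alpha^{-4}\log^{20}n)$ rounds in the CONGEST model, and
\item in time $(\log n/\alpha)^{O(1)}$ on a PRAM with $O(n+|E|)$ processors.
\end{enumerate}
Moreover, for every stable matching $M_0$ we have $|M|\le|M_0|\le(1+\alpha)|M|$. If all capacities are one, then every school matched in $M$ does at least as well as in $M_0$.
\end{theorem}

The main step is Theorem~\ref{thm:clear}. It finds fractional cutoffs at which \emph{every} school is within capacity and \emph{every} selective school is almost full. Throughout the computation, a school observes only an estimate of its own demand.

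We draw two further consequences. When capacities are at least logarithmic, the closed seats can be limited to an $\alpha$ fraction at each school. Also, the size of the lexicographically first maximal matching of a bipartite graph has an NC approximation scheme.

Finally, we show that the round complexity of near-stability is $(\log n/\alpha)^{\Theta(1)}$. We also show that the guarantee of \citet{FKPS10}, at most $\varepsilon|M|$ blocking pairs, cannot be achieved in polylogarithmically many rounds when lists are unbounded. We have not tried to optimize the exponents, and we do not decide whether exact stable matching is in NC.

\subsection{Related Work}

Stable marriage and lexicographically first maximal matching are complete for the comparator circuit class CC, which is not known to lie in NC \citep{MS92,CFL14}. \citet{FMP00} compute an exact stable matching in parallel time $\tilde O(\sqrt{|E|})$.

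In the distributed setting, \citet{FKPS10} truncate deferred acceptance and obtain at most $\varepsilon|M|$ blocking pairs in $O(\Delta^2/\varepsilon)$ rounds, where $\Delta$ is the maximum list length. \citet{KP09} show that $\Omega(\sqrt n/\log n)$ rounds are needed to exclude all pairs that improve by an $\varepsilon$ fraction of their lists, if nobody is discarded. \citet{OR15} obtain at most $\varepsilon|E|$ blocking pairs in $O(\varepsilon^{-3}\log^5 n)$ rounds. Recently, \citet{CC26} achieved almost stability in this sense in a constant number of rounds, using shared randomness. A matching with $\varepsilon|E|$ blocking pairs may have every agent in a blocking pair. Near-stability instead confines all blocking pairs to a few schools. It implies an $O(\alpha|E|)$ bound for one-to-one markets with nearly equal list lengths, but we do not claim this bound in general.

Cutoff descriptions of fair and stable matchings appear in \citet{FJ14}, \citet{AL16} and \citet{ABB24}. \citet{KMRW15} lower admission thresholds one point at a time using noisy counts, and they allow each school to keep a small fraction of its seats empty. Capacity perturbation is used by \citet{NV18} to restore the existence of stable matchings with couples.

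Besides the descent of \citet{ABB24}, we borrow several ideas. Cutting preference lists into blocks is due to \citet{OR15}. Lemma~\ref{lem:compare} is a version of the non-expansiveness of stable matching networks studied by \citet{Fed92}. Our geometric steps resemble those of \citet{LN93} for positive linear programs, and our moving targets resemble the proximal point method \citep{Roc76}.

\section{Preliminaries}

\subsection{Model}

Let $A$ be a set of applicants and $P$ a set of schools, with $n=|A|+|P|\ge4$. Let $E\subseteq A\times P$ be the set of mutually acceptable pairs. Each agent strictly ranks its acceptable partners and prefers them to being unmatched. School $p$ has capacity $c_p\in\{1,\dots,n\}$. We write $c(S)=\sum_{p\in S}c_p$ for the \textbf{weight} of $S\subseteq P$, and $W=c(P)$.

A \textbf{matching} $M\subseteq E$ gives each applicant at most one school and each school $p$ a set $M(p)$ of at most $c_p$ applicants. A pair $(a,p)\in E\setminus M$ \textbf{blocks} $M$ if $a$ prefers $p$ to her assignment, and $p$ has an empty seat or prefers $a$ to a member of $M(p)$. The matching is \textbf{stable} if no pair blocks it.

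\begin{definition}[Near-Stability]
A matching $M$ is $\alpha$-near-stable if it is stable for some integer capacities $c'_p$ with $|M(p)|\le c'_p\le c_p$ and $\sum_p(c_p-c'_p)\le\alpha|M|$.
\end{definition}

In the CONGEST model each agent is a processor that knows its own list and capacity, as well as $n$ and $\alpha$. In each round it may send $O(\log n)$ bits along each incident edge of $E$. The LOCAL model is the same without the bound on message size.

For the algorithm we may assume that $\alpha$ is a power of two with $1/(2n)\le\alpha\le1/4$, because any $\alpha\le1/n$ already forces exact stability. Let $N$ be the least power of two with $N\ge n^2$, so that $N\ge\max\{W,n+1,1/\alpha\}$. Let $L=O(\log n)$ be the least power of two with $2^L\ge2^{23}L^4N^3$. We set
\[
\kappa=N2^{-L},\qquad \gamma=\frac{\alpha}{64L^3},\qquad \nu=2^{-13},\qquad \xi=\nu\gamma,\qquad \eta=\frac{\xi}{16L}=\frac{\alpha}{2^{23}L^4}.
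\]
Note that $W2^{-L}\le\eta$. We write $(x)_+=\max\{x,0\}$.

\subsection{Cutoff scores and demand}

Each school $p$ gives its acceptable applicants distinct \textbf{scores} $s_{ap}\in\{1,\dots,n\}$, with higher scores for better applicants. Given integer cutoffs $d_p\ge1$, applicant $a$ is admissible at $p$ if $s_{ap}\ge d_p$. The \textbf{induced} assignment sends each applicant to her best admissible school. It is \textbf{fair}: if $a$ prefers $p$ to her assignment, then $p$ ranks all its assignees above $a$ \citep[Proposition~1]{ABB24}.

We extend this to fractional cutoffs $d\in[0,N]^P$. The \textbf{demand} of school $p$ is
\[
D_p(d)=\sum_{a:(a,p)\in E}q_{ap}\prod_{p'\succ_a p}(1-q_{ap'})+c_p(1-d_p)_+,
\qquad\text{where } q_{ap}=\min\{1,(s_{ap}+1-d_p)_+\}.
\]
The sum is the expected number of applicants who choose $p$ when each admission occurs independently with probability $q_{ap}$. The last term represents dummy applicants, who fill a school after it has admitted everyone. For integer cutoffs $d\ge1$, the demand is the enrolment in the induced assignment. The \textbf{load} of $p$ is $y_p=D_p/c_p$, and $D_S=\sum_{p\in S}D_p$. Observe that $y_p\ge1$ if $d_p=0$, and $y_p=0$ if $d_p=N$.

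A \textbf{lottery} $X$ draws the cutoff $X_p$ of each school independently from at most two values. We put $D(X)=\mathbb E\,D(X)$, with a slight abuse of notation. By independence, $D(X)$ is given by the formula above with each $q_{ap}$ and the dummy term replaced by their expectations. In a \textbf{demand query} the schools announce a lottery, and each school $p$ receives a number $\hat y_p$ with $|\hat y_p-y_p(X)|\le\eta$. The errors may be arbitrary within this bound.

\begin{lemma}\label{lem:basic}
The demand function has the following properties.
\begin{enumerate}
\item If $d_p\le d'_p$ for $p\in S$ and $d_p\ge d'_p$ for $p\notin S$, then $D_S(d)\ge D_S(d')$.
\item Changing one cutoff $d_p$ by $h$ changes $D$ by at most $2c_p|h|$ in $\ell_1$ norm.
\item Raising the cutoffs of a set $Z$ to $N$ changes $D$ by at most $2D_Z(d)$ in $\ell_1$ norm.
\end{enumerate}
\end{lemma}

\begin{proof}
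Consider the event that the best admitting school of an applicant lies in $S$. It is preserved by adding admissions in $S$ and by removing admissions outside $S$. The dummy terms are also monotone, so part~1 follows.

By part~1, raising the cutoffs of some set does not decrease the demand of any school outside it and does not increase the total demand. Hence the total gain outside the set is at most the loss inside. This gives part~3. It also gives part~2, because scores are distinct and so $D_p$ is $c_p$-Lipschitz in $d_p$.
\end{proof}

By taking expectations, Lemma~\ref{lem:basic} applies to lotteries as well.

\subsection{Comparing two sets of cutoffs}

We expect a school with a lower cutoff to have a higher demand. We will, however, give such a school a \emph{lower} target. The next lemma shows that two states that both meet such targets must have similar demands.

\begin{lemma}\label{lem:compare}
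Let $X$ be a lottery and $d$ a cutoff vector, with all loads at most one under both. Put $\delta=D(X)-D(d)$. Suppose that $P$ is partitioned into $P^-,P^+,P^0,Z$ such that
\begin{itemize}
\item $X_p\le d_p$ surely for $p\in P^-$, and $X_p\ge d_p$ surely for $p\in P^+$;
\item $|X_p-d_p|\le2\kappa$ surely for $p\in P^0$.
\end{itemize}
Then
\[
\|\delta\|_1\le2\sum_{p\in P^-}(\delta_p)_++2\sum_{p\in P^+}(-\delta_p)_++12c(Z)+12\kappa W.
\]
\end{lemma}

\begin{proof}
Raise the cutoffs of $Z$ to $N$ in both $X$ and $d$, and then replace $X_p$ by $d_p$ for $p\in P^0$. Let $\delta^\circ$ be the new difference of demands. Lemma~\ref{lem:basic} gives $\|\delta-\delta^\circ\|_1\le r$, where $r=4c(Z)+4\kappa W$.

The schools in $P^0\cup Z$ now have equal cutoffs in the two states. Let $S$ consist of $P^-$ and those $p\in P^0\cup Z$ with $\delta^\circ_p<0$. Lemma~\ref{lem:basic}(1) gives $\sum_{S}\delta^\circ_p\ge0$, and therefore
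\[
\sum_{S}|\delta^\circ_p|\le2\sum_{S}(\delta^\circ_p)_+=2\sum_{P^-}(\delta^\circ_p)_+.
\]
In the same way, $\sum_{P\setminus S}\delta^\circ_p\le0$ gives $\sum_{P\setminus S}|\delta^\circ_p|\le2\sum_{P^+}(-\delta^\circ_p)_+$. Passing from $\delta^\circ$ back to $\delta$ costs $r$ on the left and $2r$ on the right.
\end{proof}

\section{Coarse cutoff descent}\label{sec:descent}

We first note that lowering all cutoffs simultaneously in unit steps is too slow.

\begin{example}[Unit steps need linearly many rounds]
Take $k$ applicants and $k$ schools of capacity one, with complete lists and a common ranking on each side. Start with nobody admitted. In each round, let every empty school admit one more applicant. After $t$ rounds only $t$ pairs are matched, and all $k-t$ other schools are in blocking pairs.
\end{example}

We therefore let schools descend through whole blocks of scores. Suppose that each school $p$ has an increasing \textbf{target} function $t_p:[0,N]\to(0,1)$. Suppose also that it has a partition of $[0,N]$ into closed intervals, called \textbf{blocks}, which overlap only at endpoints and on each of which $t_p$ varies by at most $\eta$.

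The \textbf{ladder} of $p$ lists its blocks from the top down. For each block $[x,x']$ it has one \textbf{rung} for each probability
\[
\pi=0,\ \ \pi_0,\ \ (1+\eta)\pi_0,\ \ (1+\eta)^2\pi_0,\ \ \dots,\ \ 1,\qquad \pi_0=\eta/(2N),
\]
where the last value is truncated to $1$. On this rung the school uses cutoff $x$ with probability $\pi$ and cutoff $x'$ otherwise. We write $x_p$ for the lower endpoint of the current block of $p$. Let $T$ be a common upper bound on the number of rungs in a ladder.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\REQUIRE targets $t_p$ and block partitions; the bound $T$
\ENSURE a lottery $X$ and a final block for each school
\STATE Place every school on the first rung of its ladder.
\FOR{stage $s=1,\dots,L$}
\FOR{$\lceil T/\eta\rceil$ rounds}
\STATE Make a demand query for the current lottery.
\STATE Every school $p$ with $t_p(x_p)-\hat y_p>14\eta s$ moves to its next rung, if there is one.
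\ENDFOR
\ENDFOR
\end{algorithmic}
\caption{Coarse cutoff descent.}
\label{alg:descent}
\end{algorithm}

\begin{proposition}\label{prop:descent}
The output of Algorithm~\ref{alg:descent} satisfies $t_p(x_p)-\xi\le y_p(X)\le t_p(x_p)$ for every school $p$.
\end{proposition}

\begin{proof}
Let $v_p=t_p(x_p)-y_p$ be the \emph{gap} of $p$, and let $h_s=14\eta s$. Gaps are always at most one, and initially they are positive.

\emph{Single moves.} While $y_p\le1$, a move of $p$ raises its load by at most $\eta$. Indeed, with the other schools fixed, its demand within a block is $D^0+\pi(D^1-D^0)$, where $0\le D^0\le D^1\le2N$. The step from $0$ to $\pi_0$ adds at most $\eta$, and each later step adds at most $\eta D_p$. Passing to the next block does not change the cutoff. Moves of other schools can only lower $y_p$.

A move also lowers $t_p(x_p)$ by at most $\eta$. A school that moves in stage $s$ had gap more than $h_s-\eta$, so afterwards it has gap more than $h_s-3\eta$. Its gap does not decrease until it moves again. By induction, all gaps stay positive and all loads stay below one. In particular, no school reaches its last rung, where its load would be at least one. So in stage $s$ every school with gap more than $h_s+\eta$ moves.

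\emph{Conservation.} Over any period, the total demand does not fall and no value $t_p(x_p)$ rises. Hence $\sum_pc_pv_p$ does not increase, while the gap of a school that does not move in the period does not decrease.

\emph{One stage.} Define $G_s=\sum_pc_p(v_p-h_s-\eta)_+$. Let $S$ be the set of schools that move in stage $s$, and let $G$ be the value of $G_{s-1}$ at the start of this stage. By conservation, $\sum_Sc_pv_p$ does not increase during the stage. Comparing its final and initial values gives
\[
(h_s-3\eta)\,c(S)\le(h_{s-1}+\eta)\,c(S)+G,\qquad\text{that is,}\qquad 10\eta\,c(S)\le G.
\]
Each school moves at most $T$ times. So in some round of the stage the moving schools have weight at most $\eta c(S)$. At the start of that round $G_s\le\eta c(S)$, because every school that contributes to $G_s$ moves.

Consider the period from the start of that round to the end of the stage. For a school that does not move in this period, $(v_p-h_s-\eta)_+$ grows by at most the change in $v_p$. A school that moves ends with $v_p-h_s-\eta\ge-4\eta$, so its term grows by at most the change in $v_p$ plus $4\eta$. By conservation, $G_s$ grows by at most $4\eta c(S)$. Thus at the end of the stage
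\[
G_s\le5\eta\,c(S)\le G/2.
\]
Initially $G_0\le W$, so finally $G_L\le W2^{-L}\le\eta$. Hence $0<v_p\le h_L+2\eta\le\xi$ for all $p$.
\end{proof}

The descent is fast when there are few blocks. However, the lottery ignores priorities inside the final block. The next section removes this defect.

\section{Clearing cutoffs}\label{sec:clear}

\begin{theorem}\label{thm:clear}
There is a deterministic algorithm that makes $O(\alpha^{-4}\log^{20}n)$ demand queries and returns $z\in[0,N]^P$ such that
\[
1-\tfrac34\alpha\le y_p(z)\le1-\tfrac14\alpha\qquad\text{for every }p\in P.
\]
Each school acts only on the answers that it receives itself.
\end{theorem}

\subsection{Algorithm for computing clearing cutoffs}

Let $g$ be the odd function with $g(2^k-1)=k$ for $k=0,1,2,\dots$ that is linear between these points. Wherever it is differentiable,
\begin{equation}\label{eq:slope}
\frac1{1+|x|}\le g'(x)\le\frac2{1+|x|}.
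\end{equation}
Each school keeps a \textbf{centre} $z_p\in[0,N]$, a \textbf{level} $\ell_p\in\{0,\dots,L\}$ and a \textbf{base} $b_p$. They define its radius, its coordinate function and its target:
\[
\rho_p=\kappa2^{\ell_p},\qquad u_p(x)=g\Big(\frac{x-z_p}{\rho_p}\Big),\qquad t_p(x)=b_p+\gamma u_p(x).
\]
Note that $|u_p(x)|\le1$ exactly when $|x-z_p|\le\rho_p$.

Algorithm~\ref{alg:clear} works in phases. During a phase the targets are fixed, and there are cutoffs $d^*$ at which every load equals its target. The descent is run $R=12L/\xi+1$ times, which is an odd number, and each school halves its final block after each run. A run can be misled only by final blocks that contain the corresponding $d^*_p$, and such a block cannot be halved many times. So most runs end near $d^*$. Each school then moves its centre to its estimate of $d^*_p$ and, if the move was small, halves its radius. The base is adjusted so that $d^*$ almost meets the new targets.

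\begin{algorithm}[ht]
\begin{algorithmic}[1]
\ENSURE fractional cutoffs $z$
\STATE Set $z_p=0$, $\ell_p=L$ and $b_p=1-\alpha/2$ for every school $p$.
\FOR{$K=4L^2$ phases}
\STATE Each $p$ cuts $[0,N]$ into blocks at the points where $u_p$ is an integer multiple of $\eta/\gamma$.
\FOR{$r=1,\dots,R$}
\STATE Run Algorithm~\ref{alg:descent}. Let $X^r$ be its output and $B^r_p$ the final block of $p$.
\STATE Each $p$ records the lower endpoint $x^r_p$ of $B^r_p$ and splits $B^r_p$ into two equal halves.
\ENDFOR
\STATE Each $p$ computes the median $\hat x_p$ of $x^1_p,\dots,x^R_p$, and $\hat u_p=u_p(\hat x_p)$.
\STATE Each $p$ sets $z_p\leftarrow\hat x_p$, \ $b_p\leftarrow b_p+\gamma\hat u_p$, \ $\ell_p\leftarrow(\ell_p+\lfloor|\hat u_p|\rfloor-1)_+$.
\ENDFOR
\end{algorithmic}
\caption{Computing clearing cutoffs.}
\label{alg:clear}
\end{algorithm}

We fix a phase, and use bars for the corresponding quantities after its update.

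\begin{lemma}\label{lem:update}
Levels stay in $\{0,\dots,L\}$, and all target values stay in $[1-\frac58\alpha,\,1-\frac38\alpha]$. Moreover, for all $x\in[0,N]$,
\begin{equation}\label{eq:update}
|\bar u_p(x)|\le8|u_p(x)-\hat u_p|\qquad\text{and}\qquad|\bar t_p(x)-t_p(x)|\le8\gamma|u_p(x)-\hat u_p|.
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $p$. For $k=\lfloor|\hat u|\rfloor$ we have $2^k\rho\le\rho+|\hat x-z|<2^{k+1}\rho$, and $\bar\rho=\max\{\kappa,2^{k-1}\rho\}$. Hence
\[
\tfrac14(\rho+|\hat x-z|)\le\bar\rho\le\max\{\kappa,\tfrac12(\rho+|\hat x-z|)\}\le N,
\]
so $\bar\ell\le L$. Since always $|u|\le L+1$, targets differ from $1-\alpha/2$ by at most $(K+1)(L+1)\gamma\le\alpha/8$.

By \eqref{eq:slope}, the derivatives satisfy, apart from finitely many points,
\[
\bar u'(x)\le\frac2{\bar\rho+|x-\hat x|}\le\frac8{\rho+|x-z|}\le8u'(x).
\]
Integrating from $\hat x$ gives the first inequality in \eqref{eq:update}. For the second, note that $\bar t(x)-t(x)=\gamma\big(\bar u(x)-(u(x)-\hat u)\big)$, and that $\bar u(x)$ and $u(x)-\hat u$ have the same sign.
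\end{proof}

\subsection{Analysis of one phase}

The continuous function $y_p(d)-t_p(d_p)$ is positive when $d_p=0$ and negative when $d_p=N$. By the Poincar\'e--Miranda theorem these functions have a common zero. For the targets of each phase, and for the targets after the last phase, we fix such an \textbf{equilibrium} $d^*$:
\[
y_p(d^*)=t_p(d^*_p)\qquad\text{for all }p.
\]
It is used only in the analysis. Put $u^*_p=u_p(d^*_p)$, and let $e_p=|\hat u_p-u^*_p|$ be the estimation error. Call $p$ \textbf{settled} if $\ell_p=0$ and $|u^*_p|\le1/2$, and let $Y$ be the set of unsettled schools. Define
\[
\mathcal E=\sum_pc_p(e_p-\nu)_+,\qquad \Xi=\sum_pc_p(|u^*_p|-\tfrac14)_+,\qquad \sigma=\frac{\kappa W}{\gamma}.
\]
The next two lemmas bound errors in terms of the weight of the unsettled schools, and not the total weight. This is what eventually gives a guarantee for every school.

\begin{lemma}\label{lem:locate}
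$\mathcal E\le6\nu\,c(Y)+24\sigma$.
\end{lemma}

\begin{proof}
Fix a run $r$, and let $u^r_p=u_p(x^r_p)$ and $\delta^r=D(X^r)-D(d^*)$. Proposition~\ref{prop:descent} gives
\begin{equation}\label{eq:delta}
\gamma(u^r_p-u^*_p)-\xi\le\delta^r_p/c_p\le\gamma(u^r_p-u^*_p).
\end{equation}
We apply Lemma~\ref{lem:compare} to $X^r$ and $d^*$, with the following partition. Recall that $u_p$ varies by at most $\eta/\gamma<1/4$ on a block.
\begin{itemize}
\item Let $p$ be settled with $|u^r_p-u^*_p|\le1/4$. Then $|u_p|\le1$ on $B^r_p$ and at $d^*_p$, so all these points are within $\kappa$ of $z_p$. We put $p$ in $P^0$.
\item Let $p$ be settled with $|u^r_p-u^*_p|>1/4$. Then $B^r_p$ lies on one side of $d^*_p$, and we put $p$ in $P^-$ or $P^+$ accordingly. By \eqref{eq:delta} and $\xi<\gamma/4$, its term in Lemma~\ref{lem:compare} is zero.
\item Let $p\in Y$, with $d^*_p$ not in the interior of $B^r_p$. Again we put $p$ in $P^-$ or $P^+$. By \eqref{eq:delta}, it contributes at most $2\xi c_p$.
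\item Let $p\in Y$, with $d^*_p$ in the interior of $B^r_p$. We put $p$ in $P^0$ if the block has length at most $\kappa$, and in $Z$ otherwise.
\end{itemize}
Each time a school is put in $Z$, the block containing $d^*_p$ is halved. As $\kappa=N2^{-L}$, this happens at most $L$ times in the phase. Averaging over the runs yields
\[
\frac1R\sum_r\|\delta^r\|_1\le\Big(2\xi+\frac{12L}R\Big)c(Y)+12\kappa W\le3\xi\,c(Y)+12\kappa W.
\]
By \eqref{eq:delta}, we have $c_p(|u^r_p-u^*_p|-\nu)_+\le|\delta^r_p|/\gamma$. Since $\hat u_p$ is the median of the $u^r_p$, at least half of the runs have $|u^r_p-u^*_p|\ge e_p$. Therefore $\mathcal E\le\frac2{\gamma R}\sum_r\|\delta^r\|_1$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:shift}
$\bar\Xi\le16\nu\,c(\bar Y)+33\mathcal E+12\sigma$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:compare} to the new equilibrium $\bar d^*$, viewed as a lottery, and the old equilibrium $d^*$. Let $\delta=D(\bar d^*)-D(d^*)$.

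If $p\notin\bar Y$ and $e_p\le1/8$, then $|\bar u_p(d^*_p)|\le1$ by \eqref{eq:update}. So both cutoffs are within $\kappa$ of $\bar z_p$, and we put $p$ in $P^0$. Every other school goes to $P^-$ or $P^+$, according to the order of its two cutoffs. For $p\in P^-$, inequality \eqref{eq:update} gives
\[
\delta_p/c_p=\bar t_p(\bar d^*_p)-t_p(d^*_p)\le\bar t_p(d^*_p)-t_p(d^*_p)\le8\gamma e_p.
\]
Symmetrically, $-\delta_p/c_p\le8\gamma e_p$ for $p\in P^+$.

We always have $e_p\le\nu+(e_p-\nu)_+$, and $e_p\le2(e_p-\nu)_+$ when $e_p>1/8$. Hence $\sum_{P^-\cup P^+}c_pe_p\le\nu c(\bar Y)+2\mathcal E$, and
\[
\|\delta\|_1\le16\gamma\big(\nu c(\bar Y)+2\mathcal E\big)+12\kappa W.
\]
Finally, $|y_p(d^*)-\bar b_p|=\gamma e_p$ and $|y_p(\bar d^*)-\bar b_p|=\gamma|\bar u^*_p|$. Thus $|\bar u^*_p|\le e_p+|\delta_p|/(\gamma c_p)$, which gives $\bar\Xi\le\mathcal E+\|\delta\|_1/\gamma$.
\end{proof}

\subsection{Convergence}

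\begin{proof}[Proof of Theorem~\ref{thm:clear}]
Let $U$ be the weight of the schools of positive level, and put
\[
\Phi=\sum_pc_p\ell_p,\qquad\Gamma=U+4\Xi,\qquad\Psi=\Phi+4\Xi.
\]
Then $c(Y)\le\Gamma$ and $\Phi\le LU$. We show that $\Psi$ decreases geometrically, up to a negligible term.

For every school,
\[
\lfloor|\hat u_p|\rfloor\le2(|\hat u_p|-\tfrac12)_+\le2(|u^*_p|-\tfrac14)_++2(e_p-\nu)_+.
\]
The update rule for levels therefore gives
\[
\bar\Phi\le\Phi-U+2\Xi+2\mathcal E\qquad\text{and}\qquad\bar U\le U+2\Xi+2\mathcal E\le\Gamma+2\mathcal E.
\]
Substitute $c(\bar Y)\le\bar U+4\bar\Xi$ in Lemma~\ref{lem:shift}. Since $64\nu\le1/2$, we obtain
\[
\bar\Xi\le32\nu\bar U+66\mathcal E+24\sigma\le32\nu\Gamma+67\mathcal E+24\sigma.
\]
Lemma~\ref{lem:locate} gives $\mathcal E\le6\nu\Gamma+24\sigma$. As $1748\nu\le1/4$, it follows that
\begin{align*}
\bar\Psi&\le\Phi-U+2\Xi+128\nu\Gamma+270\mathcal E+96\sigma\\
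&\le\Phi-U+2\Xi+1748\nu\Gamma+6576\sigma\\
&\le\Psi-\tfrac34U-\Xi+2^{13}\sigma\ \le\ \Big(1-\frac1{4L}\Big)\Psi+2^{13}\sigma.
\end{align*}
Initially $|u^*_p|\le1$ for all $p$, so $\Psi\le(L+3)W$. Also $\sigma\le64L^3N^32^{-L}$. After $K=4L^2$ phases, the choice of $L$ gives
\[
\Psi\le(L+3)W\exp(-L)+2^{15}L\sigma\le\tfrac14+\tfrac14<1.
\]
All capacities are at least one, so every school now has $\ell_p=0$ and $|u^*_p|\le1/2$. Thus $|z_p-d^*_p|\le\kappa/2$ for all $p$. Lemma~\ref{lem:basic}(2) gives $\|D(z)-D(d^*)\|_1\le\kappa W\le\alpha/8$. The loads at $d^*$ equal the targets, so Lemma~\ref{lem:update} gives the claimed bounds on $y_p(z)$.

It remains to count queries. A school starts a phase with $O(L\gamma/\eta)=O(L^2)$ blocks and gains $R=O(L^4/\alpha)$ more. Each block has $O(L/\eta)=O(L^5/\alpha)$ rungs, so we can take $T=O(L^9/\alpha^2)$. The number of queries is $KRL\lceil T/\eta\rceil=O(L^{20}/\alpha^4)$.
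\end{proof}

\section{Near-stable matchings}\label{sec:round}

We now turn the fractional cutoffs $z$ of Theorem~\ref{thm:clear} into a matching. Let $z^+_p=\max\{z_p,1\}$, and call the schools in $S=\{p:z_p>1\}$ \textbf{selective}. Passing from $z$ to $z^+$ only removes dummy applicants. Therefore
\begin{equation}\label{eq:plus}
D_p(z^+)\le(1-\tfrac14\alpha)c_p\ \text{ for all }p,\qquad D_p(z^+)\ge(1-\tfrac34\alpha)c_p\ \text{ for }p\in S.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d_p=\lfloor z^+_p\rfloor$, and let $M$ be the assignment induced by $d$. Put $c'_p=|M(p)|$ for $p\in S$, and $c'_p=c_p$ otherwise.

\emph{Feasibility.} Rounding down the cutoff of $p$ affects at most one applicant, and rounding down the other cutoffs cannot increase $D_p$. So $|M(p)|\le D_p(z^+)+1<c_p+1$, which means that $|M(p)|\le c_p$.

\emph{Near-stability.} The matching $M$ is fair. Under the capacities $c'$, only schools outside $S$ can have empty seats. These schools admit all their acceptable applicants, so nobody prefers them to her assignment. Thus $M$ is stable for $c'$.

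The vectors $d$ and $z^+$ agree outside $S$. Lemma~\ref{lem:basic}(1) and \eqref{eq:plus} give $|M|\ge D_S(d)\ge(1-\frac34\alpha)c(S)$. As $\alpha\le1/4$, the number of closed seats is
\[
c(S)-D_S(d)\le\tfrac34\alpha\,c(S)\le\alpha|M|.
\]

\emph{Comparison with a stable matching $M_0$.} Let $d^0_p$ be the lowest score in $M_0(p)$ if $p$ is full, and $1$ otherwise. By stability, $d^0$ induces $M_0$. Every school in $S_0=\{p:z^+_p<d^0_p\}$ is full in $M_0$, so Lemma~\ref{lem:basic}(1) gives $D_{S_0}(z^+)\ge c(S_0)$. By \eqref{eq:plus} this forces $S_0=\emptyset$. Since $d^0$ is integral, we conclude that $d\ge d^0$.

This proves $|M|\le|M_0|$ and the statement on unit capacities. For $p\notin S$ we have $d_p=d^0_p=1$, and hence $|M(p)|\ge|M_0(p)|$. So $|M_0|-|M|\le c(S)-D_S(d)\le\alpha|M|$.

\emph{Implementation.} To answer a demand query, each school sends the expected value of $q_{ap}$ to each acceptable applicant $a$. Each applicant returns to each school the probability that she chooses it, and the school adds these numbers and its dummy term. Computing with absolute precision $h$ causes an error $O(n^2h)$ in each demand. So $O(\log n)$ bits suffice for accuracy $\eta$, and a query takes $O(1)$ CONGEST rounds.

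On a PRAM, a query consists of prefix products and sums along the lists, which take $O(\log n)$ arithmetic steps with $O(n+|E|)$ processors. All numbers stored by a school are dyadic rationals. Their length is $(L/\alpha)^{O(1)}$, since a phase adds $O(R+L)$ bits to the block endpoints and a ladder has at most $T$ rungs. The local work of a school is therefore $(\log n/\alpha)^{O(1)}$.
\end{proof}

For larger capacities, random rounding spreads the closed seats evenly. The result is approximately stable in the sense of \citet{KMRW15}.

\begin{proposition}
Let $\beta\in(0,1)$, and suppose that $c_p\ge48\alpha^{-2}\ln(2|P|/\beta)$ for all $p$. Within the bounds of Theorem~\ref{thm:main}, a randomized algorithm finds, with probability at least $1-\beta$, a matching that is stable for some capacities with $(1-\alpha)c_p\le c'_p\le c_p$ for every $p$.
\end{proposition}

\begin{proof}
Each school independently rounds $z^+_p$ to an adjacent integer, preserving its expectation. The coin of a school affects at most one applicant, so different applicants choose independently. The expected enrolment of $p$ is $D_p(z^+)\le c_p$. By the Chernoff bound, the enrolment deviates from this by more than $\alpha c_p/4$ with probability at most $2\exp(-\alpha^2c_p/48)\le\beta/|P|$. If no school has such a deviation, then by \eqref{eq:plus} the induced assignment is feasible and each selective school has at least $(1-\alpha)c_p$ applicants. Define $c'$ as in the previous proof.
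\end{proof}

\begin{corollary}
Given a bipartite graph with linearly ordered edges, the size of its lexicographically first maximal matching can be approximated within a factor $1+\alpha$ in deterministic parallel time $(\log n/\alpha)^{O(1)}$, with polynomially many processors.
\end{corollary}

\begin{proof}
Let every vertex have capacity one and prefer earlier edges. The lexicographically first maximal matching is then stable, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We finish by showing that the form of Theorem~\ref{thm:main} cannot be improved in the distributed setting. Part~2 below is the path argument of \citet{FKPS10}, and part~1 is a blown-up version of it. Part~3 uses the theorem of \citet{KMW16} that a constant-factor approximation of minimum vertex cover requires $\Omega(\sqrt{\log n/\log\log n})$ rounds in the LOCAL model.

\begin{theorem}\label{thm:lower}
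The following hold for deterministic LOCAL algorithms, even if all capacities are one.
\begin{enumerate}
\item For every $\varepsilon\in(0,1]$ and infinitely many $n$, finding a matching $M$ with at most $\varepsilon|M|$ blocking pairs takes $\Omega(\sqrt{n/\varepsilon})$ rounds.
\item For $n\ge1/\alpha$, finding an $\alpha$-near-stable matching takes $\Omega(1/\alpha)$ rounds.
\item For every $\alpha\le1$, finding an $\alpha$-near-stable matching and its closed seats takes $\Omega(\sqrt{\log n/\log\log n})$ rounds.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $m$ be even. Take layers $V_0,\dots,V_m$ of $k$ agents each, alternately applicants and schools. In instance $I$, all pairs in consecutive layers are acceptable, and every agent prefers the layer of smaller index. Instance $I'$ is the same without the pairs between $V_0$ and $V_1$.

Given a matching in $I$, let $f_t$ be the number of its pairs between $V_t$ and $V_{t+1}$. For even $t<m$ put $r_t=k-f_t$, and put $r_{-2}=f_{-1}=0$. Since $f_{t-1}\le r_{t-2}$, at least $(r_t-r_{t-2})_+$ agents of $V_t$ are unmatched. Each of them blocks with the $r_t$ agents of $V_{t+1}$ that are not matched into $V_t$. This gives at least $(r_t^2-r_{t-2}^2)/2$ blocking pairs between these two layers. Summing over even $t$, there are at least $r_{m-2}^2/2$ blocking pairs.

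Suppose that there are fewer than $k^2/8$ blocking pairs. Then in $I$ more than half of $V_{m-1}$ is matched into $V_{m-2}$. By the same argument for odd $t$, in $I'$ more than half of $V_{m-1}$ is matched into $V_m$. So some agent of $V_{m-1}$ must distinguish the two instances, which takes at least $m-2$ rounds.
\begin{enumerate}
\item Take $k$ large, and let $m$ be the largest even number with $m+1<k/(4\varepsilon)$. Then $\varepsilon|M|\le\varepsilon(m+1)k/2<k^2/8$. Since $n=(m+1)k$, we have $m=\Theta(\sqrt{n/\varepsilon})$.
\item Take $k=1$ and the largest even $m$ with $m+1\le1/\alpha$, and add isolated agents. Then $\alpha|M|<1$, so $M$ must be stable.
\item Given a graph $H$, run the algorithm on its bipartite double cover with arbitrary preferences. The matched agents and the closed schools form a vertex cover of size at most $3|M|$. If $\tau$ is the vertex cover number of $H$, then $|M|\le2\tau$. Projecting to $H$ gives a vertex cover of size at most $6\tau$.\qedhere
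\end{enumerate}
\end{proof}

\section{Conclusion}

We showed that closing an arbitrarily small fraction of the seats reduces the distributed complexity of stable matching from linear to polylogarithmic, and puts the problem in NC. No assumption on preferences is needed, and the output has no justified envy. Only the empty seats are subject to approximation, because the matching is induced by cutoffs.

Several questions remain. The exponents in Theorem~\ref{thm:main} are far from those in Theorem~\ref{thm:lower}, and it would be useful to narrow this gap. On a PRAM, a running time polylogarithmic in $1/\alpha$ as well as in $n$ would place exact stable matching in NC. It would also be interesting to know for which distributional constraints, such as the regional caps and budgets considered by \citet{ABB24}, the descent can be accelerated in the same way.

\end{document}
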